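\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sr}{\mathsf r}

\begin{document}
\title[Epochs of regularity for dissipative Euler flows]{Epochs of regularity for dissipative H\"older-continuous Euler flows with smooth initial data}
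\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta<\frac13$ we construct $C^\beta$ weak solutions of the unforced Euler equations on $\T$ which start from a smooth datum, have non-increasing energy, come to rest in finite time, and are smooth outside a closed set of times of Hausdorff dimension less than one. Such solutions must blow up infinitely often. This answers, for the Euler equations, the question of Bulut, Huynh and Palasek on whether wild solutions with epochs of regularity can obey an energy inequality.
\end{abstract}
\maketitle

\section{Introduction}

We consider the incompressible Euler equations
\begin{equation}\label{E}
\partial_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0
\end{equation}
on $\T=(\mathbb R/2\pi\mathbb Z)^3$.

Onsager \cite{On} predicted that an ideal fluid can dissipate energy once its H\"older exponent falls below $\frac13$. Above that exponent energy is conserved \cite{CET}. Below it, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to the non-conservative solutions of Isett \cite{Is} and to the solutions with decreasing energy of \cite{BDSV}. Non-uniqueness under the energy inequality is known for dense sets of H\"older data \cite{DSz,DRS} and for classes of data in $C^{1-}$ \cite{CZZ}. All of these dissipative solutions start from rough data.

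A second line of work looks for wild solutions with \emph{epochs of regularity}, that is, solutions which are smooth outside a small closed set of times, as Leray's solutions of the Navier--Stokes equations are. They were constructed in \cite{BCV,CL} for viscous equations, and with H\"older exponent up to $\frac13$ by De Rosa and Haffter \cite{DH} and by Bulut, Huynh and Palasek \cite{BHP}. Their energy is not monotone, and \cite{BHP} asks whether such solutions can satisfy some form of energy inequality.

The obstruction is weak--strong uniqueness \cite{BDS}. If the energy is non-increasing, an epoch of regularity can only end with the blowup of a classical solution. Blowup for \eqref{E} from smooth data was obtained recently by OpenAI \cite{OA} (see also the exposition \cite{Zh}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. To answer the question one also has to continue past such a singularity with a loss of energy, return to a smooth state, and repeat this along a Cantor set of times.

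Our main result is the following.

\begin{thm}\label{main}
Let $0<\beta<\frac13$. There are $s<1$ and a divergence-free $u^{\rm in}\in C^\infty(\T)$ with the following property. For every $T\in[1,2]$ there are a weak solution $u\in C([0,\infty);C^\beta(\T))$ of \eqref{E} with $u(0)=u^{\rm in}$, and a compact set $\mathcal B\subset(0,T]$, such that
\begin{itemize}
\item the energy $\int_{\T}|u(t)|^2$ is non-increasing on $[0,\infty)$;
\item $u(t)=0$ if and only if $t\ge T$;
\item $u$ is smooth on $([0,\infty)\setminus\mathcal B)\times\T$;
\item $\dim_{\rm Hausdorff}\mathcal B\le s$.
\end{itemize}
\end{thm}

The energy is therefore a devil's staircase. The solution is classical at almost every time, blows up infinitely often, and loses all of its energy on the singular times. Since $T$ is free, one smooth datum has a continuum of dissipative solutions. The range of $\beta$ cannot be extended beyond $\frac13$, by \cite{CET}.

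The proof alternates two steps. The first is a step of the scheme of \cite{Is,BDSV}, with time-dependent parameters as in \cite{DRS}. It lowers the \emph{defect}, which is the energy that remains to be added. The second stores the whole defect in a plane wave, and so produces a smooth solution with exactly the required energy. To leave this solution we must create a defect from zero without adding energy. We make the solution blow up through infinitely many nested shear layers. Just after the blowup time, a Reynolds stress draws energy from each layer, and that energy pays for the removal of the next finer one.

The blowup mechanism is that of \cite{OA}, which builds on the layered constructions of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. From \cite{OA} come the amplification of localized waves at a stagnation point, the sawtooth profile, and the use of an upper bound on the pressure Hessian to solve linear two-point problems. The reduced amplitude equation appears in \cite{OA,ABC}. The Hessian condition is the one in Brenier's least action principle \cite{Br}. We need the construction near a given flow, with a small force, and beyond the blowup time, so we prove it in full. Each of its steps is closed by a nonlinear two-point problem, which requires only finitely many terms of an asymptotic expansion.

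\begin{rem}
Adding dummy variables gives the same theorem on $\mathbb T^d$ for every $d\ge3$.
\end{rem}

\subsection*{Further comments and open questions}
We do not optimize $s$. By \cite{DH} it cannot be smaller than $\frac{2\beta}{1-\beta}$. We do not obtain the local energy inequality. The hypodissipative case of the question in \cite{BHP} is not settled here, because dissipation destroys the coercivity used in Lemma \ref{bvp}.

\subsection*{Outline of the paper}
Section \ref{s2} formulates the iteration and deduces Theorem \ref{main}. Section \ref{s3} reduces the iteration to the construction of one epoch. Section \ref{s4} constructs exact oscillating solutions, Section \ref{s5} treats the blowup and the energy loss that follows it, and Section \ref{s6} constructs the epoch. The appendix records standard estimates from convex integration.

\section{Preliminaries and the iteration scheme}\label{s2}

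We write $\|\cdot\|_m$ and $\|\cdot\|_{m+\alpha}$ for the spatial $C^m$ and $C^{m,\alpha}$ norms, $\langle\cdot\rangle$ for the mean, and $E(v)=\langle|v|^2\rangle$. Our conventions are $(\nabla v)_{ij}=\partial_jv_i$ and $(b\otimes k)_{ij}=b_ik_j$. For a matrix, $H\le K$ means $H\xi\cdot\xi\le K|\xi|^2$ for all $\xi$.

\emph{All velocities and forces are odd in $x$, and all stresses are even and symmetric.} In particular, velocities have mean zero and vanish at the origin. We write $\PP$ for the Leray projection and $\cR$ for the usual symmetric antidivergence \cite{BDSV}. The operator $\cR$ is bounded on $C^0$, and $\cR\dv$ is bounded on $C^\alpha$.

The Euler--Reynolds system is
\begin{equation}\label{ER}
\partial_tv+\dv(v\otimes v+R)+\nabla p=0,\qquad \dv v=0 .
\end{equation}
It gives $\frac d{dt}E(v)=2\langle R:\nabla v\rangle$. Suppose $(v^0,R^0)$ and $(v^1,R^1)$ solve \eqref{ER}, $w=v^0-v^1$ and $\eta=\eta(t)$. Then $v=(1-\eta)v^0+\eta v^1$ solves \eqref{ER}, with
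\begin{equation}\label{mix}
\begin{aligned}
R&=(1-\eta)R^0+\eta R^1+\dot\eta\,\cR w+\eta(1-\eta)\,w\otimes w,\\
E(v)&=(1-\eta)E(v^0)+\eta E(v^1)-\eta(1-\eta)E(w).
\end{aligned}
\end{equation}
In the first line $w\otimes w$ may be replaced by $\cR\dv(w\otimes w)$.

\subsection{Formulation of the iterative argument}
Fix $\beta<\frac13$, and choose $0<\nu<\frac1{10}$ so that
\[
\beta_0:=\tfrac{1-\beta}2-\beta(1+\nu)^2>0 .
\]
Put $\nu'=\nu-\nu^2/2$ and $\gamma=\nu^2/100$. Four more positive constants are chosen in the order
\[
\gamma\gg\kappa\gg\gamma_0\gg\alpha\gg\rho_* ,
\]
and we put $s=1-\kappa/10$. Given a small quantity $\rho\le\rho_*$, we write $A\lessapprox B$ for $A\lesssim\rho^{-C\alpha}B$ with $C$ absolute. Implicit constants may depend on the number of derivatives and on the parameters other than $\rho_*$. The symbol $o(1)$ refers to $\rho_*\to0$.

\begin{defn}
A \emph{transition of type $(\nu_1,\gamma_1)$} on a bounded open interval $J$ consists of a solution $(v,R)$ of \eqref{ER} and a function $e\in C(\bar J)$ with the following properties. The fields are smooth in $x$, $v$ and $e$ are locally Lipschitz in $t$, and $v\in C(\bar J;C^\beta)$. The defect $\rho=e-E(v)$ vanishes at both endpoints, and inside $J$ we have $0<\rho\le\rho_*$ and
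\begin{equation}\label{type}
\|\nabla v\|_0\le\rho^{-1-\nu_1},\qquad \|R\|_0\le\rho^{1+\gamma_1},\qquad \rho^2\le-\dot e\le\rho^{-\nu_1}.
\end{equation}
\end{defn}

The energy identity and \eqref{type} imply
\begin{equation}\label{slow}
|\dot\rho|\lesssim\rho^{-\nu_1}.
\end{equation}

\begin{prop}[Iteration]\label{iter}
Let $(v,R,e)$ be a transition of type $(\nu,\gamma_0)$ on $J$. There are a solution $(v',R')$ of \eqref{ER} with $v'\in C(\bar J;C^\beta)$, a continuous non-increasing function $e'$ equal to $e$ at the endpoints, and times $a_i<b_i<a_{i+1}$ $(i\in\mathbb Z)$ in $J$, accumulating exactly at the endpoints, such that:
\begin{enumerate}
\item[(i)] on each epoch $(a_i,b_i)$, $v'$ is a smooth solution of \eqref{E}, $R'=0$ and $e'=E(v')$;
\item[(ii)] on each $J_i=(b_i,a_{i+1})$, $(v',R',e')$ is a transition of type $(\nu,\gamma_0)$ with defect $\rho'\le\rho^{1+\nu/2}$;
\item[(iii)] $\|v'(t)-v(t)\|_\beta\lesssim\rho(t)^{\beta_0}$ and $\sum_i|J_i|^s\le|J|/4$.
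\end{enumerate}
\end{prop}

\begin{lem}\label{first}
There is a smooth solution of \eqref{E} on some $[0,t_*)$, $t_*<1$, with the following property. For every $T\in[1,2]$ it extends continuously in $C^\beta$ to a transition of type $(\nu,\gamma_0)$ on $(t_*,T)$ with $e(T)=0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(v_0,R_0,e_0)$ be given by Lemma \ref{first}, extended by zero for $t\ge T$, with $e_0=E(v_0)$ on $[0,t_*]$. Obtain $(v_{q+1},R_{q+1},e_{q+1})$ by applying Proposition \ref{iter} to every transition of stage $q$.

At stage $q$ all defects are at most $\rho_q=\rho_*^{(1+\nu/2)^q}$. By \eqref{slow}, the defect on $J$ also tends to zero with $|J|$. So (iii) shows that $v_q\in C_tC^\beta_x$ and $\|v_{q+1}-v_q\|_\beta\lesssim\rho_q^{\beta_0}$. The pair $(v_q,R_q)$ solves \eqref{ER} outside a countable closed set of times. Since $v_q$ is continuous and $R_q$ is bounded, it solves \eqref{ER} everywhere. As $\|R_q\|_0\le\rho_q$, the limit $u$ of $v_q$ is a weak solution of \eqref{E}.

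Each $e_q$ is non-increasing and $0\le e_q-E(v_q)\le\rho_q$, so $E(u)$ is non-increasing. Epochs are never modified. Those of stage one accumulate at $T$ and have positive energy. Hence $u(t)\ne0$ for $t<T$.

Let $\mathcal B$ be $[t_*,T]$ with all epochs removed. Up to a countable set it is covered by the transitions of stage $q$. Since $|J|/4\le|J|^s/2$ for $|J|\le2$, these satisfy $\sum|J|^s\le2^{1-q}$. Thus $\dim\mathcal B\le s$.
\end{proof}

\section{Proof of Proposition \ref{iter}}\label{s3}

\subsection{Mollification and local solutions}
Consider a transition of type $(\nu_1,\gamma_1)$, equal to $(\nu,\gamma_0)$ or $(\nu',\gamma)$. For a fixed $\sigma\in[\gamma_1,\frac12]$ define the functions of time
\begin{equation}\label{scales}
G=\rho^{-1-\nu_1},\qquad \ell=\rho^{\frac12+\gamma_1}G^{-1},\qquad \tau=\rho^\sigma G^{-1}.
\end{equation}
By \eqref{slow}, each interval $|t-t_i|\le2\tau(t_i)$ with $t_i\in J$ lies in $J$, and on it $\rho=(1+o(1))\rho(t_i)$.

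Let $v_\ell=\psi_{\ell(t)}*v$, where $\psi$ is a radial mollifier. We have $\partial_\ell\psi_\ell=\ell\Delta\chi_\ell$ with $\chi(x)=\int_{|x|}^\infty r\psi(r)\,dr$. So $v_\ell$ solves \eqref{ER} with
\[
R_\ell=\psi_\ell*R+\psi_\ell*(v\otimes v)-v_\ell\otimes v_\ell-\ell\dot\ell\,\chi_\ell*(\nabla v+\nabla v^T).
\]
Since $|\dot\ell|\lesssim\ell G$, the commutator estimate of \cite{CET} gives
\[
\|R_\ell\|_m\lesssim\rho^{1+\gamma_1}\ell^{-m},\qquad |E(v_\ell)-E(v)|\lesssim\ell^2G^2=o(\rho).
\]

Let $V_i$ solve \eqref{E} with $V_i(t_i)=v_\ell(t_i)$. By the local theory in H\"older spaces \cite[Proposition 3.1]{BDSV}, it exists for $|t-t_i|\le2\tau$. Put $w_i=V_i-v_\ell$ and $D_t=\partial_t+v_\ell\cdot\nabla$. Lemma \ref{pot} applies to $w_i$ with $S=R_\ell$, and we obtain
\begin{equation}\label{loc}
\begin{gathered}
\|\nabla V_i\|_m\lessapprox G\ell^{-m},\qquad \|V_i-v\|_0\lesssim\rho^{1/2},\qquad E(V_i)=E(v)+o(\rho),\\
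\|\cR w_i\|_m+\tau\|D_t\cR w_i\|_m\lessapprox\tau\rho^{1+\gamma_1}\ell^{-m},\\
\|w_i\|_m+\tau\|D_tw_i\|_m\lessapprox\rho^{\frac12+\gamma_1}\ell^{-m}.
\end{gathered}
\end{equation}
The last line follows from the previous one, because $w_i=\dv\cR w_i$ and $\tau/\ell\le\rho^{-1/2}$.

Below we use partitions $t_{i+1}=t_i+h(t_i)$, $i\in\mathbb Z$, where $\tau/2\le h\le\tau$ and $h$ has small Lipschitz constant. The map $t\mapsto t+h(t)$ is an increasing homeomorphism of $J$ without fixed points. Hence the $t_i$ accumulate exactly at the endpoints.

\subsection{The gluing and perturbation step}
\begin{lem}\label{lower}
A transition $(v,R,e)$ of type $(\nu,\gamma_0)$ can be replaced by a transition $(v_1,R_1,e)$ of type $(\nu',\gamma)$, with the same $e$, such that
\[
\rho_1=(1+o(1))\rho^{1+\nu},\qquad -\dot e\ge\rho_1^{2-\nu},\qquad \|v_1-v\|_\beta\lesssim\rho^{\beta_0}.
\]
\end{lem}

\begin{proof}
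Take $\sigma=\gamma_0$ and $h=\tau$. Let $S(t)$ be piecewise affine with $S(t_i)=i$. Glue $V_{i-1}$ to $V_i$ by \eqref{mix} on the interval $|S-i|\le\frac18$. Call the result $\bar v$, and let $\bar R$ be the trace-free part of its stress. By \eqref{loc}, $E(\bar v)=E(v)+o(\rho)$ and
\[
\|\nabla\bar v\|_m\lessapprox G\ell^{-m},\qquad
\|\bar R\|_m+\tau\|(\partial_t+\bar v\cdot\nabla)\bar R\|_m\lessapprox\rho^{1+\gamma_0}\ell^{-m}.
\]

Let $\eta$ be smooth, equal to $1$ on $[-\frac14,\frac14]$, positive on $(-\frac12,\frac12)$ and zero elsewhere. As in \cite{BDSV}, put $\eta_i=\eta(S(t)-i+\frac18\cos x_1)$. The sets $\{\eta_i\neq0\}$ are disjoint, $\eta_i=1$ when $|S-i|\le\frac18$, and $\sum_i\langle\eta_i^2\rangle\gtrsim1$. Define
\[
r(t)=\frac{e-E(\bar v)-\rho^{1+\nu}}{3\sum_i\langle\eta_i^2\rangle},\qquad \phi_i=r^{1/2}\eta_i,\qquad \Sigma=I+\frac{\bar R}r .
\]
Then $r\sim\rho$ and $|\dot r|\lesssim\rho/\tau$, and $\sum\phi_i^2\Sigma$ equals $\bar R$ plus a multiple of $I$.

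Apply Lemma \ref{mik} to each $\phi_i$, with $A=\rho^{1/2}$ and $\mu=\lceil\rho^{-\frac12-\nu-3\gamma}G\rceil$ evaluated at $t_i$. Add the resulting perturbations to $\bar v$. The new stress and the error $\rho_1-\rho^{1+\nu}$ are
\[
\lessapprox\mu^{-1}\rho^{\frac12-\gamma_0}G\lesssim\rho^{1+\nu+3\gamma-\gamma_0},
\]
which is $o(\rho_1^{1+\gamma})$. Also $\|v_1-v\|_0\lesssim\rho^{1/2}$ and $\|\nabla v_1\|_0\lesssim\rho^{-1-2\nu-3\gamma}$. The claims now follow by interpolation and from
\[
(1+\nu)(1+\nu')>1+2\nu+3\gamma,\qquad (1+\nu)\nu'>\nu,\qquad(1+\nu)(2-\nu)>2 .\qedhere
\]
\end{proof}

\subsection{Inserting epochs}
The next statement is proved in Section \ref{s6}. In it $\rho$ is a number.

\begin{prop}[One epoch]\label{epoch}
Let $0<\rho\le\rho_*$. Define $G,\ell,\tau$ by \eqref{scales} with $(\nu_1,\gamma_1)=(\nu',\gamma)$ and $\sigma=2\gamma-\kappa$. Put
\[
\vartheta=\rho^{\kappa/2},\qquad a=4\vartheta\tau,\qquad b=\tau/2,\qquad c=b+4\vartheta\tau .
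\]
Let $V$ be a smooth solution of \eqref{E} on $[0,\tau]$ with $\|\nabla V\|_m\lessapprox G\ell^{-m}$, and let $D\in[\rho/2,2\rho]$. Then on $[0,c]$ there are a solution $(v,R)$ of \eqref{ER} and a continuous function $e$ such that:
\begin{enumerate}
\item[(i)] $v\in C_tC_x^\beta$, $\|v-V\|_\beta\lesssim\rho^{\beta_0}$, and $v=V$ at $t=0$ and $t=c$;
\item[(ii)] $v$ is a smooth solution of \eqref{E} on $[a,b)$, and $e=E(v)$ on $[a,b]$;
\item[(iii)] on $[0,a)\cup(b,c]$ the defect $\rho'=e-E(v)$ satisfies $0<\rho'\lesssim\rho$, and $(v,R,e)$ has the regularity and the bounds \eqref{type} of type $(\nu,\gamma_0)$, with $\rho'$ in place of $\rho$;
\item[(iv)] $|e-E(V)-D|\lesssim\rho^2\tau$.
\end{enumerate}
\end{prop}

\subsection{Proof of the main iterative proposition}
\begin{proof}[Proof of Proposition \ref{iter}]
Apply Lemma \ref{lower}, and write $\rho$ for the new defect. Use \eqref{loc} with $\sigma=2\gamma-\kappa$ and $h=(\frac12+5\vartheta)\tau$. Starting at each $t_i$, apply Proposition \ref{epoch} to $V_i$ with $D=e(t_i)-E(V_i)$. This defines $(v',R',e')$ except on an interval of length $\vartheta\tau$ ending at $t_{i+1}$.

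On that interval glue $V_i$ to $V_{i+1}$ by \eqref{mix}, and let $e'$ be affine. By \eqref{loc},
\[
\|R'\|_0\lessapprox\rho^{1+\gamma}/\vartheta,\qquad \|\nabla v'\|_0\lessapprox G,\qquad \rho'=(1+o(1))\rho .
\]
By (iv), $e'$ drops there by $e(t_i)-e(t_{i+1})+O(\rho^2\tau)$. This lies between $\frac14\rho^{2-\nu}\tau$ and $\rho^{-\nu'}\tau$. So \eqref{type} holds with $(\nu,\gamma_0)$ there as well, and consecutive epochs are joined by a transition $J_i$.

Finally, $|J_i|\lesssim\vartheta\tau$ and $\tau\ge\rho^2$. Therefore
\[
\sum_i|J_i|^s\lesssim\int_J\vartheta^s\tau^{s-1}\,dt\le|J|\,\rho_*^{\,s\kappa/2-2(1-s)}=o(|J|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
Apply Proposition \ref{epoch} with $V=0$ and $D=\rho\ll\rho_*$, and take $a$ as the new origin of time. After the time corresponding to $c$, let $v=0$ and let $e$ decrease affinely to $0$ at time $T$.
\end{proof}

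\section{Oscillating solutions}\label{s4}

In this section the time interval is $[0,T]$ with $\frac14\le T\le1$, and we allow a force $f$ on the right of \eqref{E}. A \emph{Lagrangian map} of a solution $u$ is a family of volume-preserving diffeomorphisms $X(t,y)=y+(\text{periodic})$ with $\dot X=u\circ X$. We do not require $X(0)=\mathrm{id}$. For any family of maps $X$ we write
\[
F=\nabla X,\qquad A=\dot FF^{-1},\qquad H=-\ddot FF^{-1}.
\]
For a solution without force, $H=\nabla^2p\circ X$. An upper bound on $H$ will replace Gr\"onwall's exponential by a polynomial.

\subsection{Two-point problems}
\begin{lem}\label{bvp}
Let $F,H'$ be smooth matrix fields with $H'\le2$. Let $\Lambda\ge2$ bound $F,\dot F,\ddot F,F^{-1},H'$ in $C_tC^m$. For each $h$ there is a unique divergence-free $\zeta$ with $\zeta(0)=\zeta(T)=0$ and
\[
\PP F^T(\partial_t^2+H')(F\zeta)=\PP h .
\]
It satisfies $\|\zeta\|_{C^2_tH^m}\le C_m\Lambda^{C_m}\|h\|_{C_tH^m}$. The same holds pointwise in $y$ if $\zeta$ takes values in a fixed plane and $\PP$ is replaced by the projection onto that plane.
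\end{lem}

\begin{proof}
Put $\xi=F\zeta$. The quadratic form of the weak formulation is
\[
\iint|\dot\xi|^2-H'\xi\cdot\xi\ \ge\ (1-2\pi^{-2})\iint|\dot\xi|^2\ \gtrsim\ \Lambda^{-C}\|\zeta\|^2_{H^1_tL^2}.
\]
The Lax--Milgram lemma gives existence and uniqueness. Translations in $y$ commute with $\PP$, so we may take difference quotients. The commutators contain fewer $y$-derivatives of $\zeta$, and induction bounds $\zeta$ in $H^1_tH^m$. The equation then determines $\PP F^TF\ddot\zeta$. The operator $\PP F^TF$ is bounded below by $\Lambda^{-2}$ on divergence-free fields, and the same induction bounds its inverse on $H^m$. This controls $\ddot\zeta$ in $L^2_tH^m$, then $\dot\zeta$ in $C_tH^m$, and finally $\ddot\zeta$ in $C_tH^m$.
\end{proof}

\begin{lem}[Shadowing]\label{shadow}
Given constants $C_m$, there are $N_0$ and $c_m,a_m$ such that the following holds for large $\Lambda$. Let $X,f$ be odd, let $H\le2$, and suppose
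\begin{gather*}
\|X-y\|_{C^2_tC^m}+\|f\|_{C_tC^m}\le C_m\Lambda^{m+1}\quad\text{for all }m,\\
\epsilon:=\|\PP F^T(\ddot X-f\circ X)\|_{C_tH^3}+\|\det F-1\|_{C^2_tH^3}\le\Lambda^{-N_0}.
\end{gather*}
Then there is an odd Lagrangian map $Y$ of a solution with force $f$ such that $\|Y-X\|_{C^2_tH^3}\le\Lambda^{N_0}\epsilon$ and $\|Y-y\|_{C^2_tC^m}\le c_m\Lambda^{a_m}$ for all $m$.
\end{lem}

\begin{proof}
We must solve
\[
\Phi(Y):=\big(\PP\,\nabla Y^T(\ddot Y-f\circ Y),\ \det\nabla Y-1\big)=0 .
\]
Since $\curl(\nabla Y^TU)=\sum_i\nabla U_i\times\nabla Y_i$, the bilinear map $(Y,U)\mapsto\PP\nabla Y^TU$ is bounded from $H^3\times H^3$ to $H^3$. So, as in \cite{EM}, no derivatives are lost. The map $\Phi$ is smooth from $C^2_tH^3$ to $C_tH^3\times C^2_tH^2$. Near $X$, each of its derivatives is bounded by a power of $\Lambda$. Its second component has mean zero.

We seek $Y=X+\xi$ with $\xi=F(\zeta+\nabla\varphi)$. Here $\zeta\in C_t^2H^3$ is divergence-free and vanishes at $t=0,T$, and $\varphi\in C^2_tH^4$ has mean zero. Using $\PP\nabla\xi^TU=-\PP\nabla U^T\xi$ and the Piola identity, we find that the linearization at $X$ is
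\[
\Big(\PP F^T(\ddot\xi+H'\xi),\ \ \Delta\varphi+\dv\big[(\det F-1)(\zeta+\nabla\varphi)\big]\Big),
\]
where $H'=H^T+(\nabla f^T-\nabla f)\circ X$. This matrix has the same symmetric part as $H$. Without the term containing $\det F-1$, which has norm $O(\epsilon)$, the system is triangular. Lemma \ref{bvp} then inverts it with norm $\Lambda^C$. For $N_0$ large, the contraction principle gives a unique small solution $\omega=(\zeta,\varphi)$. The linearization there is still invertible with norm $2\Lambda^C$. Uniqueness shows that $Y$ is odd.

For the higher norms, write $\mathcal G(h,\omega)=0$ for the same equation with $X$ replaced by $X(t,\cdot+h)$. Then $\mathcal G(h,\omega(\cdot+h))=0$. The map $\mathcal G$ is smooth, and each of its derivatives is bounded by a constant times a power of $\Lambda$. By the implicit function theorem, $h\mapsto\omega(\cdot+h)$ is smooth. Differentiating $m$ times at $h=0$ bounds $\nabla^m\omega$ by a constant times a power of $\Lambda$.
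\end{proof}

\subsection{Adding a wave}
A \emph{Kelvin pair} for a matrix $A(t)$ is a solution of
\begin{equation}\label{kelvin}
\dot k=-A^Tk,\qquad \dot b=-Ab+2\,\frac{k\cdot Ab}{|k|^2}\,k,\qquad b\cdot k=0 .
\end{equation}
Let $u$ be a solution with force $f$ and Lagrangian map $X$. Put $\cL z=F\dot z+2\dot Fz$, so that $\cL\dot\zeta=(\partial_t^2+H)(F\zeta)$. Define $w$ by $w\circ X=Fz$. Then $u+w$ is a solution with the same force exactly when
\begin{equation}\label{zeq}
\cL z+z\cdot\nabla(Fz)+F^{-T}\nabla q=0,\qquad \dv z=0 .
\end{equation}

Fix $\ell\in(0,1]$, $P\ge2$, a frequency $\la$, and a weight $0<g(t)\lesssim1$. Fix $k_0$ with $P^{-1}\le|k_0|\le P$, and put $k=F^{-T}k_0$. Let $\Omega$ be a small closed ball about $0$, or all of $\T$ if $\la k_0\in\mathbb Z^3$. For functions of $(t,y,\theta)$, $2\pi$-periodic in $\theta$, let $|\cdot|_m$ be the $C^m$ norm built from $\ell\nabla_y$ and $\partial_\theta$. We write $h\preceq g$ if $|h(t)|_m\le C_mP^{p_m}g(t)$ for every $m$. We assume:
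\begin{enumerate}
\item[(W1)] $F,\dot F,\ddot F\preceq1$.
\item[(W2)] A linear operator solves $\cL z+F^{-T}\nabla q=h$, $\dv z=0$, and $h\preceq1$ implies $z,\dot z,\nabla q\preceq1$.
\item[(W3)] A linear operator, acting at each $y\in\Omega$ separately, solves $\cL z+\pi k=h$, $z\cdot k_0=0$, and $h\preceq g$ implies $z,\dot z,\pi\preceq g$.
\item[(W4)] $b\preceq g$ is even in $y$ and supported in $\Omega$, and $(b,k)$ is a Kelvin pair for $A(\cdot,y)$ at each $y$. The profile $W(\theta)\preceq1$ is odd.
\end{enumerate}
Both operators are required to commute with the reflection $y\mapsto-y$. Put $N=\la\ell$ and
\[
H^\sharp=H-2W'(\theta)\,\frac{k\cdot Ab}{|k|^2}\,k\otimes k .
\]

\begin{prop}\label{wave}
Let $r\ge2$ and $0<\sigma\le1$. There is $Q$, depending only on $r$, $\sigma$ and the exponents in (W1)--(W4), such that the following holds for large $P$. Suppose that $N\ge\max(P^Q,\la^\sigma)$ and $H^\sharp\le1$. Let $f'$ be a further force with $\|f'\|_3\le\la^{-Q}$, and suppose $\|f\|_m+\|f'\|_m\le C_m\la^{12(m+1)}$ with absolute constants $C_m$. Then there is a solution $u'$ with force $f+f'$ such that:
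\begin{enumerate}
\item[(a)] it has a Lagrangian map with $\|X'-y\|_{C^2_tC^m}\le c_m\la^{a_m}$ for all $m$, where $c_m,a_m$ are absolute;
\item[(b)] the upper bound of its matrix $H$ exceeds that of $H^\sharp$ by at most $N^{-1/2}$;
\item[(c)] $\|u'-u-w\|_r\le\la^{-r}$, where, with $\theta=\la k_0\cdot y$,
\[
w\circ X=\la^{-1}b\,W(\theta)+\ell N^{-2}\big(\bar w(t,y)+\tilde w(t,y,\theta)\big),
\]
and $|\bar w|_r\le N^{1/1000}$, $|\tilde w|_r\le N^{1/1000}g$.
\end{enumerate}
If both operators use zero initial data and $F^{-1}b$ is constant in $y$ at $t=0$, then $\bar w=\tilde w=0$ at $t=0$.
\end{prop}

\begin{proof}
\emph{Expansion.} Take $z=\ell\sum_{j=1}^MN^{-j}z_j$ and $q=\ell^2\sum_{j=2}^{M+1}N^{-j}q_j$, evaluated at $\theta=\la k_0\cdot y$. Split $z_j=\bar z_j+\tilde z_j$ into its $\theta$-mean and the remainder, and likewise $q_j$. Start from
\[
z_1=F^{-1}b\,W,\qquad \partial_\theta q_2=-2|k|^{-2}(k\cdot Ab)\,W .
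\]
By \eqref{kelvin}, this solves \eqref{zeq} at first order. With $\nabla$ standing for $\ell\nabla_y$, the equations at order $j\ge2$ are
\[
k_0\cdot\partial_\theta\tilde z_j=-\dv\tilde z_{j-1},\qquad \dv\bar z_j=0,
\]
and
\begin{multline*}
\cL z_j+F^{-T}\nabla q_j+k\,\partial_\theta q_{j+1}\\
=-\sum_{i=1}^{j-1}z_i\cdot\nabla(Fz_{j-i})-\sum_{i=2}^{j}(k_0\cdot z_i)\,\partial_\theta(Fz_{j+1-i}).
\end{multline*}
The first equation determines the component of $\tilde z_j$ along $k_0$. On the right of the last one, the only remaining unknown occurs in $(k_0\cdot\bar z_j)\partial_\theta(Fz_1)$, which has mean zero in $\theta$. So (W2) determines $\bar z_j$ and $\bar q_j$. Then (W3) determines the rest of $\tilde z_j$, together with $\tilde q_{j+1}$.

Every oscillating source contains an oscillating factor. Hence, by induction, the oscillating terms are supported in $\Omega$ and are $\preceq g$, and the mean terms are $\preceq1$. The same holds for the $\dot z_j$. Oddness is preserved, and the last assertion of the proposition follows by the same induction. Both equations in \eqref{zeq} hold up to errors $O(P^CN^{-M}\la^{m})$ in $C^m$, with $C=C(M,m)$. The divergence error obeys the same bound after one time derivative.

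\emph{The approximate map.} Let $\psi$ be the flow of $z$ and put $X^\sharp=X\circ\psi$. This is the flow of $u+w$. We have $\nabla z=\partial_\theta z_1\otimes k_0+O(P^C/N)$, and $z_1\perp k_0$. Products of matrices of the form $v\otimes k_0$ with $v\perp k_0$ vanish. So the propagator of the leading term along a trajectory is $I+(\int\partial_\theta z_1\,dt)\otimes k_0$. For $Q$ large, the propagator of $\nabla z$ is therefore $O(P^C)$ in both time directions. Differentiating $\dot\psi=z\circ\psi$ gives
\[
\|X^\sharp-y\|_{C^2_tC^m}\lesssim P^{C}\la^m .
\]
The acceleration of $u+w$ is that of $u$, minus the gradient of the added pressure, plus the error. So the matrix $H$ of $X^\sharp$ is $H^\sharp+O(P^C/N)$, evaluated along $\psi$.

\emph{Correction.} Truncate $X^\sharp-y$ smoothly at spatial frequency $\la^2$. By the last display, this changes any fixed $C^2_tC^m$ norm by less than any fixed negative power of $\la$, once $Q$ is large. The truncated map has $C_t^2C^m$ norms at most $C_m\la^{2m+1}$, with absolute constants. Lemma \ref{shadow} applies to it with $\Lambda=\la^{12}$ and $\epsilon\le\la^{-M\sigma/2}$, provided $M$, and then $Q$, are large. This gives (a).

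Interpolating between (a) and the $H^3$ bound shows that $\|X'-X^\sharp\|_{C^2_tC^{r+2}}$ is less than any prescribed negative power of $\la$, if $M$ is large. Both maps and their inverses are bounded in $C^{r+2}$ by a power of $\la$ depending only on $r$. This gives (b) and (c).
\end{proof}

\section{Blowup and loss of energy}\label{s5}

Let $Q_0$ be a large absolute constant. Given $\la_0$, define
\begin{gather*}
Q_n=Q_0+n,\qquad L_{n+1}=\la_n^{Q_n},\qquad \la_{n+1}=L_{n+1}^{Q_n},\qquad \delta_n=\la_{n+1}^{-9/10},\\
T^*=\tfrac12,\qquad T_0=T_1=1,\qquad T_{n+1}=T^*+L_n^{-1/2}\quad(n\ge1).
\end{gather*}
In this section $o(1)$ refers to $\la_0\to\infty$, uniformly in $n$. The exponents $C$ in $\la_n^C$ are absolute and do not depend on $Q_0$. Note that $\log\la_{n+2}$ is bounded by a fixed power of $\log L_n$.

\begin{prop}\label{blow}
Let $\la_0$ be large. Let $u_0$ solve \eqref{E} on $[0,1]$, with a Lagrangian map which satisfies Proposition \ref{wave}(a) for $\la=\la_0$. Suppose that
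\[
H\le\tfrac12,\qquad |\nabla u_0(t,0)-\be_2\otimes\be_1|\le(\log\la_0)^{-10}.
\]
Then there is a solution $(v,R)$ of \eqref{ER} with $v\in C([0,1];C^{1/3})$ and $\|v-u_0\|_{1/3}\le\la_1^{-1/2}$, such that:
\begin{enumerate}
\item[(a)] $v$ is a smooth solution of \eqref{E} on $[0,T^*)$ and on $[T_2,1]$. On $[0,\frac14]\cup[T_2,1]$ we have $\|v-u_0\|_0\le\la_1^{-0.997}$ and $\|\nabla v\|_0\le\la_1^{0.003}$.
\item[(b)] On $(T^*,T_2]$ the pair $(v,R)$ is smooth, and
\[
E(v(0))-E(v)=(1+o(1))\sd,\qquad\|R\|_0\lesssim\sd^{1.1},\qquad\|\nabla v\|_0\le\sd^{-0.8}.
\]
Here $\sd(t)$ is positive and non-decreasing, $\sd(T^*+)=0$ and $\sd(T_2)=\delta_1$.
\end{enumerate}
\end{prop}

\subsection{The layers}
We construct solutions $u_n$ on $[0,T_n]$ with forces $f_1+\dots+f_n$. Their Lagrangian maps satisfy Proposition \ref{wave}(a) for $\la=\la_n$, and $H_n\le1-2^{-n-1}$. For $n\ge1$ we also require the following, where $B=A_{n-1}(t,0)$ and $\eps_n^\circ=(\log\la_{n+1})^{-4}$.
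\begin{enumerate}
\item[(S$_n$)] There is a Kelvin pair $(b_n,k_n)$ for $B$ with
\[
|A_n(t,0)-B-b_n\otimes k_n|\le\la_n^{-1/2}.
\]
Complete $\bn_1=b_n/|b_n|$ and $\bn_2=k_n/|k_n|$ to an orthonormal frame, of either orientation, and put $B_{ij}=\bn_i\cdot B\bn_j$. At time $T^*$ we have $|b_n||k_n|=L_n$, $B_{21}=c_n$ and $B_{31}=c_n\eps_n$, where
\[
|c_n-1|\le\tfrac12-2^{-n-1},\qquad \tfrac12\le\eps_n/\eps_n^\circ\le2 .
\]
\end{enumerate}
Note that $|B|+|\dot B|\le\la_{n-1}^C\le L_n^{1/100}$.

\emph{The forces.} Let $I_n$ be the second quarter of $[T^*,T_{n+1}]$. Let $\chi_n$ be an even bump function, rescaled to the ball $|x|\le\la_n^{-3}$, with $\langle\chi_n^2\rangle=1$. With the frame of (S$_n$) taken at time $T^*$, put
\[
R_n=\varphi_n(t)^2\chi_n(x)^2\,\Sigma_n,\qquad\Sigma_n=I-\tfrac14(\bn_1\otimes\bn_2+\bn_2\otimes\bn_1),\qquad f_n=-\dv R_n .
\]
To define $\varphi_n$, divide $I_n$ into $\lceil\la_{n+1}^{1/100}\rceil$ equal intervals. On each of them let $\varphi_n$ be a multiple of a rescaled bump function. Choose the multiples so that
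\begin{equation}\label{level}
\sd(t)=\delta_{n+1}+\tfrac12L_n\int_{T^*}^t\varphi_n^2\qquad(T_{n+2}\le t\le T_{n+1})
\end{equation}
increases by the same factor on each interval and ends at $\delta_n$. That factor is $1+o(1)$, and
\[
\varphi_n^2\lesssim\sd\,\frac{\log\la_{n+2}}{L_n|I_n|}=o(\sd).
\]
Hence $\|f_n\|_m\le C_m\delta_n\la_n^{12+3m}$. All the forces vanish for $t\le T^*$.

\emph{The inductive step.} We obtain $u_{n+1}$ from $u_n$ by Proposition \ref{wave}, with
\[
\ell=\sigma=1,\quad P=L_{n+1},\quad\la=\la_{n+1},\quad\Omega=\{|y|\le P^{-1}\},\quad f'=f_{n+1}.
\]
Condition (W1) holds by induction, and (W2) follows from Lemma \ref{bvp} with $z=\dot\zeta$. We take an odd profile with $W'(0)=1$, $-P^{-2}\le W'\le1$ and $\|W\|_m\lesssim P^{2m}$. The remaining data come from the next lemma, after its amplitude $b$ is multiplied by an even cutoff at scale $P^{-1}$ with values in $[0,1]$ and equal to $1$ near $0$.

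\begin{lem}\label{amp}
There are $k_0$ and $g$ for which (W3) holds, and an even amplitude $b\preceq g$ on $\Omega$ which solves \eqref{kelvin}, such that
\begin{equation}\label{sign}
-\la_{n+1}^{-1}\le k\cdot A_nb\le\la_n^CL_{n+1}\quad\text{on }[0,T_{n+1}]\times\Omega .
\end{equation}
At $y=0$ the pair $(b,k)$ satisfies the conditions of (S$_{n+1}$) at time $T^*$. If $n\ge1$, then $g\le\exp(-\frac12\log^2\la_{n+1})$ for $t\le T^*-L_n^{-1/3}$.
\end{lem}

Granting the lemma, \eqref{sign} shows that the upper bound of $H^\sharp$ exceeds that of $H_n$ by at most $L_{n+1}^{-1/2}$. So the bound on $H_{n+1}$ follows from Proposition \ref{wave}(b), and (S$_{n+1}$) follows from (c).

The exponents and constants in (W1)--(W4) are absolute, while $Q_n$ and $\la_n$ tend to infinity. We may therefore use orders $r=r_n\to\infty$, with all $r_n$ above any fixed $r_0$. Letting $r_n$ grow slowly enough, we obtain
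\begin{equation}\label{inc}
\begin{aligned}
\|u_{n+1}-u_n\|_m&\le\la_{n+1}^{m-0.998}&&\text{for }m\le r_n,\\
\|u_{n+1}-u_n\|_{r_n}&\le\la_{n+1}^{-1}&&\text{for }n\ge1,\ t\le T^*-L_n^{-1/3}.
\end{aligned}
\end{equation}

\subsection{Amplification}
\begin{proof}[Proof of Lemma \ref{amp}]
First let $n=0$. Take $g=1$ and solve (W3) as an initial value problem. Prescribe
\[
b=L_1\be_1,\qquad k=\cos\eps_1^\circ\,\be_2+\sin\eps_1^\circ\,\be_3\qquad\text{at }(t,y)=(T^*,0),
\]
with $F^{-1}b$ independent of $y$ at time $T^*$. For the exact shear $A=\be_2\otimes\be_1$, the component $k_2$ is constant, $\dot b_1=2k_1k_2b_1/|k|^2$, and $k\cdot Ab=k_2b_1\gtrsim L_1$. On $\Omega$ the true matrix differs from this shear by $o(\eps_1^\circ)$. The claims follow.

Now let $n\ge1$. We drop the index from $L_n,c_n,\eps_n,A_n$.

\emph{The reduced equation.} Put
\[
h=\sqrt{c/L},\qquad\bar x=(\eps\,\eps_{n+1}^\circ)^{-1/2},\qquad t_0=T^*-\bar x/\sqrt{cL},\qquad x=\sqrt{cL}\,(t-t_0).
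\]
In this proof $x$ is a stretched time, and a prime denotes $d/dx$. On $[t_0,T_{n+1}]$ we have $0\le x\le\bar x+2$. Both $\bar x$ and $1/\eps$ are bounded by powers of $\log L$. We write $\cO$ for any quantity bounded by $L^{-1/3}$ times a power of $\log L$.

By \eqref{kelvin}, the antisymmetric matrix $S_{ij}=\bn_i\cdot\dot\bn_j$ has $S_{21}=B_{21}$, $S_{31}=-B_{31}$ and $S_{32}=-B_{23}$. On our time interval, and for $y\in\Omega$, the components in the moving frame satisfy
\[
A_{ij}=B_{ij}+L(1+\cO)\delta_{i1}\delta_{j2}+O(L^{-1}),\qquad B_{21}=c+\cO,\qquad B_{31}=c\eps+\cO .
\]
Choose $k_0$ so that $k(t_0,0)=\bn_3(t_0)$. Write the components of $k$ and $b$ as
\[
k=(hM_1,M_2,M_3),\qquad b=(U_1,hU_2,hU_3).
\]
In components, the linear parts of \eqref{kelvin} are $-(A^T+S)k$ and $-(A+S)b$. The terms $B_{21}$ cancel in the $(1,2)$ entry of $A^T+S$. Thus $M_1'=-2\eps M_3$, $M_2'=-M_1$ and $M_3'=0$, up to errors $\cO|M|$. The limiting system is nilpotent, so
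\[
M=(-\omega',\omega,1)+\cO,\qquad\text{where }\omega=\eps x^2 .
\]
Put $\Gamma=1+\omega^2$. Up to errors $\cO|U|$, we find
\begin{gather*}
k\cdot Ab=c\big[(\omega+\eps)U_1-\omega'U_2\big],\qquad U_3=\omega'U_1-\omega U_2,\\
U_1'=-U_2,\qquad U_2'=-2U_1+\frac{2\omega}{c\Gamma}\,k\cdot Ab .
\end{gather*}
Without the errors, this is $(\Gamma U_1')'=2(1-\eps\omega)U_1$. Make the Liouville substitution
\[
\varsigma=\int_0^x\Gamma^{-1/2},\qquad\sY=\Gamma^{1/4}U_1,\qquad\sZ=-\Gamma^{3/4}U_2+\tfrac12\Gamma^{-1/4}\omega\omega'U_1 .
\]
Since $\frac14\Gamma''-\frac1{16}\Gamma'^2/\Gamma=3\eps\omega-\eps\omega^3/\Gamma$, we obtain
\begin{equation}\label{YZ}
\partial_\varsigma\sY=\sZ,\qquad\partial_\varsigma\sZ=(2+\eps\omega/\Gamma)\,\sY,
\end{equation}
up to errors $\cO(|\sY|+|\sZ|)$. We have $\varsigma\le2\eps^{-1/2}$, and the value $\bar\varsigma$ at time $T^*$ is at least $\eps^{-1/2}$.

The ratio $\sr=\sZ/\sY$ satisfies $\partial_\varsigma\sr=2-\sr^2+O(\eps)(1+\sr^2)$. So an interval $|\sr-\sqrt2|\le C\eps$ is invariant forward in time, and $|\sr+\sqrt2|\le C\eps$ is invariant backward. This gives two exact solutions $(\sY_\pm,\sZ_\pm)$ with
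\[
\sY_\pm(0)=1,\qquad\sr_\pm=\pm\sqrt2+O(\eps),\qquad\sY_\pm\sim e^{\pm\sqrt2\varsigma}.
\]

\emph{The operator in (W3).} Put $g=e^{\sqrt2(\varsigma-\bar\varsigma)}$ for $t\ge t_0$, and $g=g(t_0)$ for $t\le t_0$. As $\eps^{-1/2}\ge2^{-1/2}\log^2\la_{n+1}$, we have
\begin{equation}\label{small}
g\le\exp(-\tfrac12\log^2\la_{n+1})\quad\text{until }\varsigma=\tfrac12\eps^{-1/2}.
\end{equation}
For $t\ge t'\ge t_0$, the propagator of the equation for $b$ is at most $\la_n^Cg(t)/g(t')$. Solve (W3) on $[0,t_0]$ by Lemma \ref{bvp} in the plane $k_0^\perp$, with $z=\dot\zeta$. Then continue forward by Duhamel's formula. This costs a factor $\la_n^C$ relative to the weight $g$. The side conditions do not depend on $y$, so $y$-derivatives are bounded by differentiating the equation.

\emph{The growing solution.} At $y=0$ put $\varkappa=-1/\sr_-(0)$ and $\xi_*=\bn_1-\varkappa h^{-1}\bn_2$, with the frame taken at $t_0$. Solve the homogeneous two-point problem in $k_0^\perp$ with
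\[
\zeta(0)=0,\qquad \zeta(t_0)=F(t_0,0)^{-1}\xi_* .
\]
Put $\xi=F\zeta$ and $b=F\dot\zeta=\dot\xi-A\xi$, and continue $b$ forward. Since $\ddot\xi+H\xi$ is parallel to $k$ and $H\le1$, at $y=0$ we have
\[
\xi_*\cdot\dot\xi(t_0)=\int_0^{t_0}|\dot\xi|^2-H\xi\cdot\xi\ \ge0 .
\]
Therefore, at time $t_0$,
\[
\sY+\varkappa\sZ=\xi_*\cdot b\ge-\xi_*\cdot A\xi_*\ge\tfrac12\varkappa Lh^{-1}-O(L^{1/100}h^{-2})\ge1 .
\]
The functional $\sY+\varkappa\sZ$ annihilates the decaying solution. So $b(\cdot,0)$ has a coefficient $\gtrsim1$ along the growing solution, and both of its coefficients are at most $\la_n^C$. It follows that, for $\varsigma\ge\frac12\eps^{-1/2}$,
\[
\sr=\sqrt2+O(\eps),\qquad U_1\ge\la_n^{-C}g/g(t_0),\qquad\omega\ge\tfrac14 .
\]

In this range we substitute $-U_2/U_1=\Gamma^{-1/2}\sr-\omega\omega'/(2\Gamma)$ and $\omega'^2=4\eps\omega$. We get
\begin{align}
\frac{k\cdot Ab}{cU_1}&=\omega+\eps+\frac{\omega'\sr}{\Gamma^{1/2}}-\frac{2\eps\omega^2}\Gamma+\cO=\omega+O(\eps^{1/2}),\label{coup}\\
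\frac{|(b\times k)\cdot Ab|}{cU_1^2}&=\Big|\frac{U_2(U_2-\omega U_3)}{U_1^2}-1+\eps\omega\Big|+\cO
=\sr^2-1+\frac{\eps\omega}\Gamma+\cO=1+O(\eps).\notag
\end{align}
Moreover $|b|=(1+\cO)U_1$ and $|k|=\Gamma^{1/2}+\cO$. At time $T^*$ we have $\omega=1/\eps_{n+1}^\circ$. Hence
\[
c_{n+1}=\frac{k\cdot Ab}{|k||b|}=c+O(\eps_{n+1}^\circ),\qquad
\eps_{n+1}=\frac{|(b\times k)\cdot Ab|}{|b|\,k\cdot Ab}=(1+o(1))\eps_{n+1}^\circ .
\]

Finally, normalize $b$ so that $|b||k|=L_{n+1}$ at $(T^*,0)$. Then $|b|+|\nabla_yb|\le\la_n^CL_{n+1}g$. For $\varsigma\ge\frac12\eps^{-1/2}$, \eqref{coup} gives $k\cdot Ab\ge\la_n^{-C}L_{n+1}g$ at $y=0$. So $k\cdot Ab>0$ throughout $\Omega$, whose radius is $\la_n^{-Q_n}$. At earlier times, \eqref{sign} follows from \eqref{small}.
\end{proof}

\subsection{Continuation past the singular time}
\begin{proof}[Proof of Proposition \ref{blow}]
By \eqref{inc}, the $u_n$ converge in $C([0,T^*];C^{1/3})$, and smoothly on compact subsets of $[0,T^*)$. The limit $v$ solves \eqref{E} there. On $[T_2,1]$ we put $v=u_1$, whose force vanishes there. This gives (a).

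Fix $n\ge1$. On $[T_{n+2},T_{n+1}]$, the field $u_{n+1}$ solves \eqref{ER} with stress $R_n$. On the support of $R_n$, (S$_n$) and $\|u_n\|_2\le\la_n^2$ give
\[
\Sigma_n:\nabla u_n=-\tfrac14(1+o(1))L_n .
\]
Integrating by parts and using \eqref{inc}, we may replace $u_n$ by $u_{n+1}$ in $\langle R_n:\nabla u_n\rangle$ with relative error $o(1)$. So in both $u_n$ and $u_{n+1}$, the stress $R_n$ removes energy at the rate $\frac12(1+o(1))L_n\varphi_n^2$.

By time $T_{n+2}$, the stress $R_{n+1}$ has removed the energy $(1+o(1))\delta_{n+1}$ from $u_{n+1}$. By \eqref{inc}, $E(u_{n+1}(0))=E(v(0))+o(\delta_{n+1})$. With $\sd$ as in \eqref{level}, we conclude that
\[
E(v(0))-E(u_{n+1}(t))=(1+o(1))\,\sd(t)\qquad(T_{n+2}\le t\le T_{n+1}).
\]

In the last quarter of $[T^*,T_{n+1}]$ both $u_{n+1}$ and $u_n$ are unforced, and $\sd=\delta_n$. There we pass from $u_{n+1}$ to $u_n$ by \eqref{mix}. This costs a stress $O(\la_{n+1}^{-0.997})\le\delta_n^{1.1}$, and it changes the energy by $o(\delta_n)$. The pieces for different $n$ now fit together.

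It remains to remove $R_n$. On each subinterval of $I_n$, apply Lemma \ref{mik} to $u_{n+1}$ with $\phi=\varphi_n\chi_n$ and $\Sigma=\Sigma_n$. Use the H\"older exponent $\frac1{100}$, let $\tau$ be the length of the subinterval, and take
\[
A=\sd^{0.499},\qquad\ell=\sd^{10/9}\le\la_{n+1}^{-1},\qquad\mu=\lceil\sd^{-5/4}\rceil .
\]
Here $\sd$ is frozen at the left endpoint, and $\tau^{-1}\le\sd^{-1/80}$. The hypotheses follow from \eqref{inc} if $r_0$ is large. The remaining stress is $O(\sd^{1.1})$. The energy changes by $3\varphi_n^2+O(\sd^{1.1})=o(\sd)$. The perturbation has gradient $O(\sd^{-0.76})$ and $C^{1/3}$ norm $O(\sd^{0.08})$. This proves (b).

Finally, for each $j\ge0$ we have $\|v-u_j\|_{1/3}\le\la_{j+1}^{-1/2}$ on $[0,T_{j+1}]$. This gives the bound on $v-u_0$ and the continuity at $T^*$.
\end{proof}

\section{Construction of an epoch}\label{s6}

We now prove Proposition \ref{epoch}. Put
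\[
K=\rho^{-\kappa},\qquad\la_0=\lceil K\tau^{-1}\rho^{-1/2}\rceil,\qquad N=\la_0\ell\sim\rho^{-\gamma}.
\]
Then $\rho^{-1}\le\la_0\le\rho^{-2}$ and $\vartheta=K^{-1/2}$. We rescale time by $V\mapsto\tau V(\tau t)$, which multiplies energies and stresses by $\tau^2$. Write $\hat D=\tau^2D\sim(K/\la_0)^2$.

\subsection{Storing the defect}
Since $\tau G=K\rho^{2\gamma}$, the flow $X$ of $V$ with $X(0)=\mathrm{id}$ satisfies
\[
|F-I|_m+|\dot F|_m+|\ddot F|_m\lesssim N^{-1}.
\]
We use Proposition \ref{wave} with $P=K$, $g=1$, $\Omega=\T$, $k_0=\be_1$, $b(0)=\be_2$, $r=20$, $\sigma=\gamma/3$ and no force. The profile is
\[
W=\sin\theta+K'\sin^3\theta,\qquad\text{with }K'\sim K\text{ chosen so that }\la_0^{-2}\langle W^2\rangle=\hat D .
\]
We solve (W2) and (W3) with zero initial data. Here (W3) is an ordinary differential equation with small coefficients, and (W2) is the linearized Euler equation around $V$. Schauder estimates and Gr\"onwall's lemma solve the latter with a loss $\ell^{-C\alpha}\le K$. The exponents in (W1)--(W4) are thus absolute, and we fix $\kappa$ so small that $N\ge K^Q$. Also $|b-\be_2|_m+|k-\be_1|_m\lesssim N^{-1}$ and $H^\sharp=O(K/N)$.

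We obtain a solution $u_0$ of \eqref{E} on $[0,1]$. Since $W'(0)=1$, it satisfies $\nabla u_0(t,0)=\be_2\otimes\be_1+O(N^{-1/2})$. So it meets the hypotheses of Proposition \ref{blow}. We claim that $w=u_0-V$ obeys
\begin{equation}\label{bat}
\begin{gathered}
\|w\|_0\lesssim\hat D^{1/2},\qquad\|\nabla w\|_0\lesssim K,\qquad E(u_0)=E(V)+\hat D+O(\rho^{10}),\\
\|\cR\dv(w\otimes w)\|_\alpha+\|\cR w\|_\alpha\lessapprox\hat D/K .
\end{gathered}
\end{equation}
The first two bounds follow from Proposition \ref{wave}(c). At $t=0$ we have $w=\la_0^{-1}W(\la_0x_1)\be_2+O(\la_0^{-20})$. Repeated integration by parts shows that this is orthogonal to $V$ up to $O(\rho^{10})$, which gives the energy.

For the second line, let $w_1$ be the leading term of $w$. We have $\|w\otimes w-w_1\otimes w_1\|_\alpha\lessapprox\hat DN^{-1/2}$. Because $b\cdot k=0$, in Eulerian variables
\[
\dv(w_1\otimes w_1)=\la_0^{-2}W^2\dv(b\otimes b-\be_2\otimes\be_2).
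\]
Split $W^2$ into its mean and its oscillating part, and apply \eqref{phase} to the latter. This gives $\|\cR\dv(w_1\otimes w_1)\|_\alpha\lessapprox\hat D/N$. Finally, $\|\cR w(0)\|_\alpha\lessapprox K\la_0^{-2}\sim\hat D/K$. Lemma \ref{pot}, with $S=-\cR\dv(w\otimes w)$, propagates this bound.

Let $(v,R)$ be given by Proposition \ref{blow}. We keep it on $[3\vartheta,T_2]$, and note that $T_2\le\frac12+\vartheta$. It remains to join it to $V$ on both sides.

\subsection{Releasing the stored energy}
Let $U$ be the solution $v$ restricted to $[T_2,T_2+3\vartheta]$. Choose $\eta(t)$ as follows:
\begin{itemize}
\item on the first third of this interval, $\eta$ increases from $0$ to $\delta_0/\hat D$;
\item on the second third it is constant;
\item on the last third it increases to $1$.
\end{itemize}
On the first and last thirds we let $\delta_1+\eta\hat D$ grow exponentially. Then
\[
0\le\dot\eta\hat D\lesssim\vartheta^{-1}\log(1/\rho)\,(\delta_1+\eta\hat D).
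\]

Let $\tilde u$ equal $U$ on the first third and $u_0$ on the last. On the middle third, where $\eta\hat D=\delta_0$, let it pass from $U$ to $u_0$ by \eqref{mix}. By Proposition \ref{blow}(a), this costs a stress of at most $\delta_0/K$ and changes the energy by $o(\delta_0)$. Since $\|\tilde u-u_0\|_{1/3}\le\la_1^{-1/2}$, the bounds \eqref{bat} on $\|w\|_0$, $\cR w$ and $\cR\dv(w\otimes w)$ also hold for $w=\tilde u-V$.

Redefine $v=(1-\eta)\tilde u+\eta V$ on this interval, and $v=V$ afterwards. Use \eqref{mix} in the form containing $\cR\dv(w\otimes w)$. We obtain
\begin{equation}\label{ramp}
\delta_1+E(U)-E(v)\sim\delta_1+\eta\hat D,\qquad\|R\|_0\le K^{-1/3}(\delta_1+\eta\hat D).
\end{equation}

On $[0,3\vartheta]$ we do the same with time reversed, taking for $U$ the smooth solution of Proposition \ref{blow} on that interval. This joins $V$ at time $0$ to $U$ at time $3\vartheta$, again with \eqref{ramp}.

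\subsection{The energy profile}
We return to the original units, and put $\delta_*=\delta_1/\tau^2$. Let $E_*$ be the energy on the epoch $[a,b]$. By \eqref{bat} and Proposition \ref{blow}, $E_*=E(V)+D+O(\rho^2\tau)$. Define
\[
\delta=E_*-E(v)\ \text{ on }(b,c],\qquad\delta=\delta_*+E_*-E(v)\ \text{ on }[0,3\vartheta\tau].
\]
By Proposition \ref{blow}(b) and \eqref{ramp}, on each of these intervals $\delta$ is positive and $O(\rho)$. It is also comparable to a function which increases with the distance from the epoch.

Set $e=E_*$ on $[a,b]$. On $[3\vartheta\tau,a]$ let $e$ decrease affinely from $E_*+\delta_*$ to $E_*$. On the two remaining intervals let $\dot e=-4\delta^2$. There the defect is $\rho'=(1+o(1))\delta$. Hence $\rho'^2\le-\dot e\le1$ outside the epoch, and (ii) and (iv) hold.

We check the other two inequalities in \eqref{type}.

\emph{The stress.} Just after time $b$, the bound follows from Proposition \ref{blow}(b). Where \eqref{ramp} applies, we have $\|R\|_0\lesssim\rho^{\kappa/3}\rho'$. There $\rho'\gtrsim\delta_1\ge\rho^{C_0}$, where $C_0=2Q_0^2Q_1^2$ is absolute. So $\|R\|_0\le\rho'^{\,1+\gamma_0}$ if we take $\gamma_0=\kappa/(4C_0)$. Elsewhere $R=0$.

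\emph{The gradient.} Wherever $v$ involves the layers of Section \ref{s5}, we have $\rho'\lesssim\delta_0/\tau^2$. Proposition \ref{blow} then gives $\|\nabla v\|_0\le1/\rho'$, because $\tau\ge\la_0^{-2}$. Elsewhere
\[
\|\nabla v\|_0\lesssim K/\tau=\rho^{-1-\nu'-2\gamma},
\]
which suffices because $\nu'+2\gamma<\nu$ and $\rho'\lesssim\rho$. This proves (iii).

Finally, $\|v-V\|_\beta\lesssim\rho^{1/2}\la_0^\beta+\tau^{-1}\la_1^{-1/2}\lesssim\rho^{\beta_0}$, which gives (i). This completes the proof of Proposition \ref{epoch}, and hence of Theorem \ref{main}.\qed

\appendix
\section{Estimates from convex integration}

The following results are standard. We state them with free parameters and recall why they hold. Throughout, $0<\alpha<1$ and $0<\ell\le1$.

\begin{lem}\label{pot}
Let $v,v'$ be divergence-free on a time interval of length $O(\tau)$, with $\|\nabla v\|_{m+\alpha}+\|\nabla v'\|_{m+\alpha}\lesssim\tau^{-1}\ell^{-m}$. Let $w$ be divergence-free, with mean zero, and solve
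\[
\partial_tw+v\cdot\nabla w+w\cdot\nabla v'+\nabla q=\dv S .
\]
Then $\|\cR w(t)\|_\alpha\lesssim\|\cR w(t_0)\|_\alpha+\tau\sup\|S\|_\alpha$. If $w(t_0)=0$ and $\|S\|_{m+\alpha}\lesssim\delta\ell^{-m}$, then
\[
\|\cR w\|_{m+\alpha}+\tau\|(\partial_t+v\cdot\nabla)\cR w\|_{m+\alpha}\lesssim\tau\delta\ell^{-m}.
\]
\end{lem}

\begin{proof}
This is the argument of \cite[Proposition 3.4]{BDSV}; see also \cite[Section 4]{BHP}. For $z=(-\Delta)^{-1}\curl w$, the field $(\partial_t+v\cdot\nabla)z$ is a sum of Calder\'on--Zygmund operators applied to $\nabla v\otimes z$, $\nabla v'\otimes z$ and $S$. Transport estimates and Gr\"onwall's lemma bound $z$. The fields $z$ and $\cR w=\cR\curl z$ are images of each other under such operators. The commutator with $v\cdot\nabla$ is bounded by \cite[Proposition D.1]{BDSV}.
\end{proof}

We also use the stationary phase estimate \cite[Proposition C.2]{BDSV}. Suppose that $\nabla\Phi$ is close to $I$, $\|\nabla\Phi\|_m\lesssim\ell^{-m}$, $\|a\|_m\lesssim A\ell^{-m}$, and $\mu\ell\gtrsim\mu^\sigma$ for a fixed $\sigma>0$. Then, uniformly in $j\in\mathbb Z^3\setminus\{0\}$,
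\begin{equation}\label{phase}
\|\cR(ae^{i\mu j\cdot\Phi})\|_\alpha\lesssim A\mu^{\alpha-1}.
\end{equation}
Here and in the next lemma, only derivatives up to an order depending on $\sigma$ are used.

\begin{lem}\label{mik}
Let $v$ be odd and divergence-free on a time interval of length $O(\tau)$, and put $D_t=\partial_t+v\cdot\nabla$. Suppose that $\tau\|\nabla v\|_0$ is small and $\|\nabla v\|_m\lesssim\tau^{-1}\ell^{-m}$. Let $\phi$ be an even function vanishing at the ends of the interval, and let $\Sigma$ be even and symmetric with $|\Sigma-I|\le\frac14$. Assume
\[
\|\phi\|_m+\tau\|D_t\phi\|_m\lesssim A\ell^{-m},\qquad\|\Sigma\|_m+\tau\|D_t\Sigma\|_m\lesssim\ell^{-m}.
\]
For an integer $\mu$ with $\mu\ell\gtrsim\mu^\sigma$, there is an odd divergence-free $w$, vanishing wherever $\phi$ and $\nabla\phi$ do, such that $\|w\|_0+\mu^{-1}\|\nabla w\|_0\lesssim A$ and
\begin{gather*}
\partial_tw+\dv(v\otimes w+w\otimes v+w\otimes w-\phi^2\Sigma+R')=0,\\
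\|R'\|_0+\big|E(v+w)-E(v)-\langle\phi^2\operatorname{tr}\Sigma\rangle\big|\lesssim\mu^{\alpha-1}(A\tau^{-1}+A^2\ell^{-1}).
\end{gather*}
\end{lem}

\begin{proof}
We follow \cite[Sections 5--6]{BDSV}. Let $\mathsf W(S,\xi)$, for $|S-I|\le\frac12$, be the Mikado flows of \cite{DSz}. They have mean zero, $\mathsf W\otimes\mathsf W$ has mean $S$, and both $\mathsf W$ and $\mathsf W\otimes\mathsf W$ are divergence-free in $\xi$. Placing the pipes in pairs exchanged by $\xi\mapsto-\xi$, with opposite signs, makes $\mathsf W$ odd. Write $\mathsf W=\curl_\xi\Psi$ with $\Psi$ even. Let $\Phi$ be the inverse flow of $v$, and put
\[
w=\mu^{-1}\curl\big(\phi\,\nabla\Phi^T\,\Psi(\nabla\Phi\,\Sigma\,\nabla\Phi^T,\mu\Phi)\big)=w_o+w_c,\qquad w_o=\phi\,\nabla\Phi^{-1}\mathsf W .
\]
Then $\|w_c\|_0\lesssim A/(\mu\ell)$.

Expand in Fourier series in $\xi$. Since $D_t\Phi=0$, the field $D_tw+w\cdot\nabla v$ is a rapidly convergent sum of terms as in \eqref{phase}, with amplitude $A/\tau$. Since $\dv_\xi(\mathsf W\otimes\mathsf W)=0$, the field $\dv(w_o\otimes w_o-\phi^2\Sigma)$ is such a sum with amplitude $A^2/\ell$. Applying $\cR$ to both, and adding the products which contain $w_c$, gives the bound on $R'$. One integration by parts in $\langle v\cdot w\rangle$ and in the oscillating part of $\langle|w_o|^2\rangle$ gives the energy bound.
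\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{Br} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989).
\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).
\bibitem{BCV} T. Buckmaster, M. Colombo, V. Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. 24 (2022).
\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. 72 (2019).
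\bibitem{BHP} A. Bulut, M. K. Huynh, S. Palasek, \emph{Epochs of regularity for wild H\"older-continuous solutions of the hypodissipative Navier--Stokes system}, arXiv:2201.05600.
\bibitem{CL} A. Cheskidov, X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).
\bibitem{CZZ} A. Cheskidov, Z. Zeng, D. Zhang, \emph{Admissible solutions of the Euler equations}, arXiv:2610.22491.
\bibitem{CET} P. Constantin, W. E, E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the Euler equations up to Onsager's critical exponent}, arXiv:2004.00391.
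\bibitem{DSz} S. Daneri, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
\bibitem{DH} L. De Rosa, S. Haffter, \emph{Dimension of the singular set of wild H\"older solutions of the incompressible Euler equations}, arXiv:2102.06085.
\bibitem{EM} D. Ebin, J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970).
\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).
\bibitem{On} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento 6, Supplemento 2 (1949).
\bibitem{OA} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026.
\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
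\end{thebibliography}
\end{document}
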